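\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fg}{{\mathfrak g}}
\def\im{{\rm i}}

\numberwithin{equation}{section}

\begin{document}

\title{On modified scattering in the energy space for the 1D cubic
Schr\"odinger equation with a localized perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
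\maketitle

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation (NLS) on the
line with an exponentially localized perturbation, which may be large,
nonlinear and non autonomous. We prove that every solution bounded in $H^1$ is
asymptotic, outside $|x|=o(t)$, to a free wave with a logarithmic phase
correction. The data need not be small or localized. Integrated local decay
upgrades this to convergence in $H^1(\R)$. For repulsive potentials we deduce
modified scattering of all finite energy solutions. For trapping potentials
with several eigenvalues, under the hypotheses of Cuccagna and Maeda, we deduce
that small energy solutions resolve into a standing wave and a modified free
wave.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper concerns the long time behavior, for $(t,x)\in[0,\infty)\times\R$,
of the solutions of
\begin{equation}\label{NLS}
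\im u_t=-u_{xx}+2|u|^2u+F(t,x).
\end{equation}
The model is $F=V(t,x)u+\gamma(t,x)|u|^2u$, with coefficients decaying
exponentially in $x$, but the way $F$ depends on $u$ will play no role. Our
hypotheses are as follows.

\begin{itemize}
\item[(H1)] $u\in C([0,\infty),H^1(\R))$ solves \eqref{NLS} and
$\sup_t\|u(t)\|_{H^1}<\infty$.
\item[(H2)] For some $a>0$ the function $\ell(t):=\|e^{a|x|}F(t)\|_{L^2}$ is
bounded.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume (H1)--(H2). Then there are $h_+\in H^1(\R)$ and a real function
$\theta(t,k)$, defined for $t$ large and $k\neq0$ and locally absolutely
continuous in $t$, such that
\begin{equation}\label{eq:decomp}
u(t)=e^{\im t\partial_x^2}e^{\im\theta(t,D)}h_++r(t),\qquad
\lim_{t\to\infty}\|r(t)\|_{L^2(|x|\ge\delta t)}=0\ \text{ for all }\delta>0,
\end{equation}
\begin{equation}\label{eq:phaselaw}
\lim_{t\to\infty}t\,\partial_t\theta(t,\cdot)=-|\widehat h_+|^2
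\quad\text{in }L^1_{loc}(\R\setminus\{0\}).
\end{equation}
Furthermore, as $t\to\infty$,
\begin{equation}\label{eq:physical}
e^{\im t\partial_x^2}e^{\im\theta(t,D)}h_+
=\frac{e^{\im\frac{x^2}{4t}+\im\theta(t,\frac x{2t})}}{\sqrt{2\im t}}\,
\widehat h_+\Big(\frac x{2t}\Big)+o_{L^2(\R)}(1).
\end{equation}
\end{theorem}

The term $r(t)$ contains whatever is trapped by the perturbation. It disappears
under the next hypothesis.

\begin{itemize}
\item[(H3)] Either $F\equiv0$, or
$\displaystyle\int_0^\infty\big(\|e^{a|x|}F(t)\|_{H^1}^2
+\|e^{-a|x|/2}u(t)\|_{H^1}^2\big)\,dt<\infty$.
\end{itemize}

\begin{theorem}\label{thm:complete}
Assume (H1)--(H3). Then in \eqref{eq:decomp} we have
$\|r(t)\|_{H^1(\R)}\to0$ as $t\to\infty$.
\end{theorem}

Hypothesis (H3) is the typical outcome of a virial argument. We give two
applications to the equation
\begin{equation}\label{NLSV}
\im u_t=-u_{xx}+V(x)u+2|u|^2u,\qquad u(0)=u_0\in H^1(\R),
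\end{equation}
where $V\in C^1(\R,\R)$ and $|V(x)|+|V'(x)|\le Ce^{-a_0|x|}$ for some $a_0>0$.

\begin{theorem}\label{thm:repulsive}
Suppose $xV'(x)\le0$ for all $x$. Then for every $u_0\in H^1(\R)$ there are
$h_+\in H^1(\R)$ and $\theta$, satisfying
\eqref{eq:phaselaw}--\eqref{eq:physical}, such that
\[
\lim_{t\to\infty}
\|u(t)-e^{\im t\partial_x^2}e^{\im\theta(t,D)}h_+\|_{H^1}=0 .
\]
\end{theorem}

For trapping potentials we adopt the hypotheses of Cuccagna and Maeda
\cite{CM}.

\begin{itemize}
\item[(H4)] $V$ is a Schwartz function. The operator $-\partial_x^2+V$ has
$n\ge2$ eigenvalues $\omega=(\omega_1,\dots,\omega_n)$, and
$m\cdot\omega\ne0$ for all $m\in\Z^n\setminus\{0\}$.
\item[(H5)] The potential $V_*$ obtained by removing the eigenvalues with $n$
Darboux transformations is not identically zero and satisfies $xV_*'\le0$.
\item[(H6)] The Fermi golden rule holds. That is, for each $m$ in the set
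$\mathbf R_{\min}$ of minimal resonant indexes, the distorted Fourier
transform of the function $G_m$ is nonzero at one at least of the points
$\pm\sqrt{m\cdot\omega}$. Here $\mathbf R_{\min}$ and $G_m$ are defined in
\cite[Section 1.1]{CM}.
\end{itemize}

\begin{theorem}\label{thm:trapping}
Assume (H4)--(H6). There is $\epsilon_0>0$ such that, if
$\|u_0\|_{H^1}<\epsilon_0$, then
\[
\lim_{t\to\infty}\|u(t)-e^{\im\vartheta(t)}Q_+
-e^{\im t\partial_x^2}e^{\im\theta(t,D)}h_+\|_{H^1}=0 .
\]
Here $Q_+$ is the profile of a (possibly zero) standing wave of \eqref{NLSV},
$\vartheta$ is real, and $h_+\in H^1(\R)$ and $\theta$ satisfy
\eqref{eq:phaselaw}--\eqref{eq:physical}.
\end{theorem}

\begin{remark}
By conservation of mass and energy, Theorem \ref{thm:main} applies to every
$H^1$ solution of \eqref{NLSV}, whatever the size, sign and spectrum of $V$. In
the non autonomous case it applies to every solution bounded in $H^1$.
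Multiplying $u$ by a cutoff, one can also allow an arbitrary interaction inside
a bounded interval, for instance a delta potential.
\end{remark}

\begin{remark}
By \eqref{eq:phaselaw} we have $\theta=-|\widehat h_+|^2\log t+o(\log t)$ in
$L^1_{loc}(\R\setminus\{0\})$. The phase is an explicit functional of $u(t)$,
see \eqref{eq:theta}. One should not expect to replace $o(\log t)$ by a
constant. Indeed, Xi Chen \cite{XC} shows that the standard ansatz with a fixed
profile can fail for smooth data without weights, already for $F\equiv0$.
\end{remark}

\begin{remark}
In the integrable case $F\equiv0$, the paper \cite{XC} also proves, for all
$L^2$ data, a strong $L^2$ asymptotic representation with a fixed amplitude and
a unimodular phase factor. Our contribution is the case $F\neq0$, in which the
scattering data of $u(t)$ are not conserved and the radiation is not read off
from them.
\end{remark}

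\begin{remark}
Cuccagna \cite{Cu}, extending \cite{CKP}, proves small energy scattering in
dimension 3 for the NLS with a trapping potential and nonlinearity
$\gamma(t)|u|^2u$. He points out that the method reaches dimension 1 for
quintic nonlinearities, while the cubic one is long range and is left open.
This long range obstruction is the subject of the present paper. We stress that
we need the cubic coefficient to tend to a positive constant as
$|x|\to\infty$. So a modulation $\gamma(t)$ acting on the whole line is not
covered, and neither is the focusing equation. We also do not describe $r(t)$
for large solutions in a trapping potential.
\end{remark}

We recall what is known about \eqref{NLSV}. For $V=0$ and localized data,
modified scattering is due to Zakharov and Manakov, Its, and Deift and Zhou,
see \cite{DZ} and its references; Hayashi and Naumkin \cite{HN} treat small
data without using integrability. Deift and Zhou \cite{DZ2}, and later Chen,
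Liu and Tian \cite{CLT}, allow higher order perturbations of the integrable
equation, for localized data and in a perturbative regime. With a potential,
modified scattering is known for small localized data when there is no
eigenvalue \cite{Na,GPR,CP} or one eigenvalue \cite{Ch}. For large data in
$H^1$ and short range powers $|u|^{p-1}u$, $p>5$, Lafontaine \cite{La} proves
scattering for repulsive potentials. For the same powers and time dependent
potentials, Soffer and Stewart \cite{SS} split bounded solutions into a free
wave and a weakly localized part. Theorems \ref{thm:repulsive} and
\ref{thm:main} are counterparts of these two results for $p=3$.

With two or more eigenvalues, the discrete modes lose energy through the
nonlinear Fermi golden rule, and they feed the radiation at a slow rate for all
times. This is an obstacle for methods based on weighted norms. Global
descriptions with an internal mode in dimension 1 are very recent, see
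\cite{CDKP} for the quartic Klein--Gordon equation. For the cubic NLS, the
virial inequalities of Kowalczyk, Martel and Mu\~noz \cite{KMM} led in
\cite{CM} to the selection of a standing wave, but only locally in space.
Theorem \ref{thm:trapping} supplies the missing description of the radiation.

Our proof does not follow the evolution of the scattering data of $u(t)$. We
observe instead that the Zakharov--Shabat Lax pair \cite{ZS} can be corrected
so as to be exact for \eqref{NLS}, when the spectral parameter lies in a strip.
Along almost every ray $x=ct$ the solution tends to 0. This makes the Lax
equation on the ray contractive for outgoing frequencies, and so it has a Weyl
solution determined by the distant future. Together with the Weyl solution at
$x=+\infty$, it provides time independent scattering data for the outgoing
waves (Section \ref{sec:data}). These data are merely boundary values of
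holomorphic functions. We rescale at a point where nontangential limits exist,
and prove that the limit is explicit. A mass inequality then turns weak
convergence into strong convergence (Section \ref{sec:dispersion}).

Several ideas come from elsewhere. The use of the time part of the Lax pair on
a boundary is familiar from \cite{Fo,Sa}. Section \ref{sec:velocity} adapts
Nakanishi's Morawetz estimate \cite{Nak} and the construction of the asymptotic
velocity in \cite{DG}. Rescaling at a boundary point of a Weyl function comes
from work on universality for orthogonal polynomials \cite{Lu,ELS}. The limit
problem is the parabolic cylinder model of Its, used in \cite{DZ}. Section
\ref{sec:complete} uses the conserved quantities of \cite{KVZ,KT}, in the
spirit of \cite{HKV}.

Finally, some notation. We write $D=-\im\partial_x$,
$\widehat h(k)=(2\pi)^{-1/2}\int e^{-\im kx}h\,dx$,
$\langle h,h'\rangle=\int h\overline{h'}dx$, $\C_+=\{\Im z>0\}$ and
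$\sigma_3={\rm diag}(1,-1)$. On $\C^2$ we use the form
$[\psi,\psi']=\psi_1\overline{\psi_1'}-\psi_2\overline{\psi_2'}$, and we set
$[\psi]=[\psi,\psi]$. The group of the matrices of determinant 1 which preserve
this form is $SU(1,1)$, and $su(1,1)$ is its Lie algebra. Implicit constants
may depend on $a$ and on the bounds in (H1)--(H2).

\section{Weyl functions and the Lax pair}\label{sec:lax}

\subsection{Weyl functions}

Let $u\in H^1(\R)$ and $z\in\C$, and set $\eta=\Im z$. We consider
\begin{equation}\label{eq:dirac}
\psi_x=\cX\psi,\qquad
\cX=\begin{pmatrix}\im z/2&u\\ \overline u&-\im z/2\end{pmatrix}.
\end{equation}
Its solutions satisfy
\begin{equation}\label{eq:formx}
\partial_x[\psi]=-\eta|\psi|^2 .
\end{equation}
The transfer matrix $M(x,y)$ from $y$ to $x$ is entire in $z$, belongs to
$SU(1,1)$ for real $z$, and obeys
\begin{equation}\label{eq:M}
|M(x,y)|\le\exp\big(|\eta||x-y|/2+\|u\|_{L^2}|x-y|^{1/2}\big).
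\end{equation}

Let $\eta>0$. By Weyl theory, see \cite{De,BG}, each of the equations
\begin{equation}\label{eq:riccati}
f_x=\overline u-\im zf-uf^2,\qquad g_x=u+\im zg-\overline ug^2
\end{equation}
has exactly one solution of modulus at most 1 on $\R$. These solutions are
holomorphic in $z\in\C_+$. They depend continuously on $u\in L^2$, locally
uniformly in $(x,z)$. If $u$ has compact support, then $f$ vanishes to the
right of the support and $g$ to the left. We set
\begin{equation}\label{eq:Lambda}
\Lambda(x,z)=-\int_x^\infty uf\,dy,\qquad \Lambda_*(z)=\Lambda(-\infty,z),
\end{equation}
\[
N=\frac{|f|^2}{1-|f|^2},\qquad S=\frac{|f|}{1-|f|^2}.
\]
We will use the nonlinear Plancherel identity of Sylvester--Winebrenner and
Denisov, see \cite[Theorem 1.1]{BG}, where the spectral parameter is half of
ours. It states that the boundary values of $f$ satisfy
\begin{equation}\label{eq:plancherel}
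-\int_\R\log(1-|f(x,s)|^2)\,ds=2\pi\int_x^\infty|u|^2dy .
\end{equation}

\begin{lemma}\label{lem:weyl}
For $\eta>0$ the following facts hold.
\begin{itemize}
\item[(1)] We have
\[
N(x)+\eta\int_x^\infty|f|^2\le\frac1\eta\int_x^\infty|u|^2,\qquad
|f(x)|\le2\int_x^\infty e^{-\eta(y-x)}|u(y)|dy .
\]
The function $g$ satisfies the mirror images of these bounds.
\item[(2)] We have $1\le(1-|f|^2)^{-1}\le e^{2\Re\Lambda}$ and, for
$x\ge x_0$,
\[
\Re\Lambda(x,z)\le\Re\Lambda(x_0,z)+1+\int_x^{x+1/\eta}|u|\,dy .
\]
\item[(3)] If $v=1_{(x,\infty)}u$ with $x\in[-\infty,\infty)$, then
\[
|\Lambda(x,z)-\im\langle(z-D)^{-1}v,v\rangle|
\le4\eta^{-3}\|v\|_{L^\infty}^2\|v\|_{L^2}^2 .
\]
\item[(4)] For $x\in\R$, the function $2\Re\Lambda(x,\cdot)$ is the Poisson
integral of $-\log(1-|f(x,\cdot)|^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:riccati},
$\partial_x|f|^2=2\eta|f|^2+2(1-|f|^2)\Re(uf)$. Hence
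\[
N_x\ge2\eta S^2-2|u|S\ge\eta|f|^2-\eta^{-1}|u|^2 .
\]
Integrating, we get the first bound in (1) for compactly supported $u$, and
then for all $u$ by approximation. The second bound follows from
\begin{equation}\label{eq:duhamel}
f(x)=-\int_x^\infty e^{\im z(y-x)}(\overline u-uf^2)(y)\,dy .
\end{equation}
The linear term in \eqref{eq:duhamel} contributes
$\im\langle(z-D)^{-1}v,v\rangle$ to $\Lambda$. The other term has
$L^2(x,\infty)$ norm at most $4\eta^{-3}\|v\|_{L^\infty}^2\|v\|_{L^2}$. This
gives (3).

The function $E=e^{2\Re\Lambda}(1-|f|^2)$ tends to 1 as $x\to+\infty$ and
satisfies $E_x=-2\eta e^{2\Re\Lambda}|f|^2$. So $E\ge1$, and
\[
\eta\int_x^{x+1/\eta}e^{2\Re\Lambda}dy\le\tfrac32E(x)
\le\tfrac32e^{2\Re\Lambda(x_0)} .
\]
Since $|\Lambda_x|\le|u|$, we obtain (2).

Finally, $2\Re\Lambda$ is harmonic and nonnegative, and by (1) it is at most
$2\eta^{-1}\int_x^\infty|u|^2$. So it is the Poisson integral of a positive
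measure of mass at most $2\pi\int_x^\infty|u|^2$. By (2) and Fatou's theorem
this measure dominates $-\log(1-|f|^2)ds$. Now \eqref{eq:plancherel} yields
(4).
\end{proof}

\subsection{Time evolution}

From now on we assume (H1)--(H2), and $f,g,\Lambda$ depend also on $t$. Set
\[
\cT=-z\cX+\begin{pmatrix}-\im|u|^2&\im u_x\\
-\im\overline u_x&\im|u|^2\end{pmatrix},\qquad
\cF=\begin{pmatrix}0&-\im F\\ \im\overline F&0\end{pmatrix}.
\]
The matrices $\cT+z\cX$ and $\cF$ are in $su(1,1)$. Equation \eqref{NLS} is
equivalent to
\begin{equation}\label{eq:curvature}
\cX_t-\cT_x+\cX\cT-\cT\cX=\cF .
\end{equation}
To remove the right hand side we introduce, for $x\ge0$ and $|\eta|<a/2$,
\[
\cR(t,x,z)=-\int_x^\infty M(x,y)\cF(t,y)M(y,x)\,dy .
\]
This matrix is traceless and holomorphic in $z$, and it belongs to $su(1,1)$
for real $z$. By \eqref{eq:M} and the Cauchy estimates, for $|\eta|\le a/4$ we
have
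\begin{equation}\label{eq:R}
|\cR(t,x,z)|\lesssim e^{-ax}\ell(t),\qquad
|\cR(t,x,z)-\cR(t,x,\Re z)|\lesssim|\eta|e^{-ax}\ell(t).
\end{equation}

For $z\in\C_+$, two solutions of \eqref{eq:dirac} are
\[
\psi^+=e^{\frac\im2(zx-z^2t)+\Lambda}\binom1f,\qquad
\psi^-=e^{-\frac\im2(zx-z^2t)+\int_{-\infty}^x\overline ug}\binom g1 .
\]
Letting $x\to-\infty$ we find $\det(\psi^+,\psi^-)=e^{\Lambda_*}$.

\begin{lemma}\label{lem:time}
\begin{itemize}
\item[(1)] For $0<\eta<a/2$ we have $\psi^+_t=(\cT+\cR)\psi^+$ in $x>0$, in the
sense of distributions. If $u$ vanishes for $|x|\le1$, this equation holds also
at $x=0$.
\item[(2)] For almost every $c>0$ the coefficients of
\begin{equation}\label{eq:ray}
\frac{d\psi}{dt}=(c\cX+\cT+\cR)(t,ct,z)\,\psi
\end{equation}
are locally integrable, and $\psi^+(t,ct,z)$ solves \eqref{eq:ray} whenever
$0<\eta<a/2$.
\item[(3)] For all $z\in\C_+$ we have
$\displaystyle\partial_t\Lambda_*
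=\im\int_\R\frac{Ff+\overline Fg}{1-fg}\,dx$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_n=b(x/n)\,\varrho_n*u$, where $\varrho_n$ is a mollifier in $x$ and
$b\in C_c^\infty$ equals 1 near 0. Then $u_n$ is Lipschitz in $t$, smooth and
compactly supported in $x$, and solves \eqref{NLS} with a source $F_n$. We have
$u_n(t)\to u(t)$ in $H^1$ and $F_n(t)\to F(t)$ in $L^1$, with bounds uniform in
$t$. Notice here that the terms with derivatives of $b(x/n)$ are $O(n^{-1/2})$
in $L^1$.

Set $d_n=\partial_t\psi_n^+-\cT_n\psi_n^+$. It vanishes for large $x$, and
\eqref{eq:curvature} gives $\partial_xd_n=\cX_nd_n+\cF_n\psi_n^+$. Therefore
\begin{equation}\label{eq:dn}
d_n(x)=-\int_x^\infty M_n(x,y)\cF_n(y)\psi_n^+(y)\,dy .
\end{equation}
By Lemma \ref{lem:weyl}(1), for fixed $z$ and locally uniformly in $t$, we have
$|\psi_n^\pm|\lesssim e^{\mp\eta x/2}$, and the Wronskian of $\psi^\pm_n$ is
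bounded below. Hence $|M_n(x,y)|\lesssim e^{\eta|x-y|/2}$. So $d_n\to\cR\psi^+$
and $\psi_n^+\to\psi^+$ pointwise and locally boundedly, while $\cT_n\to\cT$ in
$L^2_{loc}$. This proves (1). By Fubini's theorem there is a subsequence such
that, for almost every $c$, $\partial_xu_n(t,ct)\to u_x(t,ct)$ in
$L^2_{loc}(0,\infty)$. This proves (2).

For (3) we differentiate $\det(\psi^+_n,\psi_n^-)$ at a point to the left of
the support of $u_n$. There $\partial_t\psi_n^-=\cT_n\psi^-_n$, so by
\eqref{eq:dn}
\[
\partial_te^{\Lambda_{*,n}}=-\int\det(\cF_n\psi_n^+,\psi_n^-)\,dy
=\im e^{\Lambda_{*,n}}\int\frac{F_nf_n+\overline F_ng_n}{1-f_ng_n}\,dy .
\]
Since $1-|f_n|$ is bounded below, we can pass to the limit.
\end{proof}

The first component of (1), with $\Lambda_x=uf$ and \eqref{eq:riccati}, gives
\begin{equation}\label{eq:Lambdat}
\Lambda_t=\im\Lambda_{xx}+\im\Lambda_x^2-2z\Lambda_x-2\im|u|^2+O(e^{-ax})
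\qquad(x>0,\ 0<\eta\le a/4).
\end{equation}

\section{The asymptotic velocity}\label{sec:velocity}

We set $\cV=\R$ if
\begin{equation}\label{eq:weakH3}
\int_0^\infty\ell(t)\|e^{-a|x|}u(t)\|_{H^1}dt<\infty,
\end{equation}
and $\cV=\R\setminus\{0\}$ otherwise.

\begin{lemma}\label{lem:velocity}
\begin{itemize}
\item[(1)] For each compact $I\subset\cV$,
\[
\int_1^\infty\int_{x/2t\in I}
\Big(\big|\big(D-\tfrac x{2t}\big)u\big|^2+|u|^4\Big)\frac{dx\,dt}t<\infty .
\]
\item[(2)] There is a finite positive measure $\mu$ on $\cV$ such that
\[
\lim_{t\to\infty}\int\varphi(x/2t)|u(t,x)|^2dx=\int\varphi\,d\mu
\quad\text{for all }\varphi\in C_c(\cV).
\]
Moreover $\limsup_{t\to\infty}\|u(t)\|_{L^2(|x|\ge Lt)}\to0$ as $L\to\infty$.
\item[(3)] There is a sequence $\tau_n\to\infty$ such that, for all $z\in\C_+$
and all $c>0$ with $\mu(\{c/2\})=0$,
\[
f(\tau_n,c\tau_n,z)\to0,\qquad
\Re\Lambda(\tau_n,c\tau_n,z)\to\int_{c/2}^\infty\frac{\eta\,d\mu(s)}{|z-s|^2}.
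\]
If $\cV=\R$, then also
$\Re\Lambda_*(\tau_n,z)\to\int_\R\eta|z-s|^{-2}d\mu(s)$.
\end{itemize}
\end{lemma}

\begin{proof}
The densities $\rho=|u|^2$ and $j=\Im(\overline uu_x)$ satisfy, as one checks by
mollification,
\begin{equation}\label{eq:local}
\begin{aligned}
\rho_t&=-2j_x+2\Im(\overline uF),\\
j_t&=-\partial_x\big(2|u_x|^2+\rho^2-\tfrac12\rho_{xx}+\Re(\overline uF)\big)
+2\Re(\overline Fu_x).
\end{aligned}
\end{equation}
Let $v=x/2t$. Let $A$ be a smooth real function with support in $\cV$ and with
$A''\in C_c^\infty$. The quantity
\[
\mathcal I(t)=\int\big((A(v)-vA'(v))\rho+A'(v)j\big)dx
\]
is bounded, and \eqref{eq:local} gives
\[
\mathcal I'=\frac1t\int A''(v)\Big(|(D-v)u|^2+\frac{|u|^4}2\Big)dx
-\frac1{16t^3}\int A^{(4)}(v)\rho\,dx+e(t),
\]
where $|e|\lesssim\int_{v\in{\rm supp}A}|F|(|u|+|u_x|)dx$. We have
$e\in L^1(1,\infty)$, by (H2) if $A$ vanishes near 0 and by \eqref{eq:weakH3}
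otherwise. Taking $A$ convex, we obtain (1).

By (1), $\mathcal I(t)$ has a limit for every $A\in C_c^\infty(\cV)$. The
function $m=\int A(v)\rho\,dx$ solves $m'=(\mathcal I-m)/t$ up to an integrable
error, so it has the same limit. This defines $\mu$. Next let $b$ be smooth and
nonnegative, equal to 0 for $|x|\le1/2$ and to 1 for $|x|\ge1$. The time
derivative of $\int b(x/R)\rho\,dx$ is $O(R^{-1}+e^{-aR/2})$. Integrating on
$[0,t]$ with $R=Lt$, we complete the proof of (2).

By (1) we can choose $\tau_n\to\infty$ such that the inner integral in (1)
tends to 0 along $\tau_n$, for all $I$. By (2) and (H1), it follows that
$\|u(\tau_n)\|_{L^\infty(x\ge c\tau_n)}\to0$. Thus $f(\tau_n,c\tau_n,z)\to0$.
For real $\varphi\in C_c^\infty(\cV)$ and $u_\varphi=\varphi(v)u$, along
$\tau_n$ we have
\[
(z-D)\big((z-v)^{-1}u_\varphi\big)=u_\varphi+o_{L^2}(1).
\]
Hence $\langle(z-D)^{-1}u_\varphi,u_\varphi\rangle\to
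\int\varphi^2(s)(z-s)^{-1}d\mu(s)$. We let $\varphi$ approximate
$1_{(c/2,\infty)}$, or the constant 1 when $\cV=\R$. Then (2) and Lemma
\ref{lem:weyl}(3) give (3).
\end{proof}

\section{Scattering data for the outgoing waves}\label{sec:data}

By Lemma \ref{lem:velocity}(1) we have $\int_1^\infty|u(t,ct)|^4dt<\infty$ for
almost every $c>0$. The function $u$ is uniformly continuous in $(t,x)$,
because $u$ is bounded in $H^1$ and $u_t$ in $H^{-1}$. So, for these $c$,
\begin{equation}\label{eq:raydecay}
\lim_{t\to\infty}u(t,ct)=0 .
\end{equation}
We fix $c>0$ satisfying \eqref{eq:raydecay}, Lemma \ref{lem:time}(2) and
$\mu(\{c/2\})=0$. It can be taken arbitrarily small. We set
\[
\Omega=\{z:\ \Re z>c,\ 0<\Im z<a/4\}.
\]

The matrix in \eqref{eq:ray} is the sum of $(c-z)\cX$, of an element of
$su(1,1)$ and, by \eqref{eq:R}, of a term $O(\eta e^{-act})$. Therefore, for
$z\in\Omega$, the solutions of \eqref{eq:ray} satisfy
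\begin{equation}\label{eq:formt}
\frac d{dt}[\psi]\ge
\eta\big(2\Re z-c-2|u(t,ct)|-Ce^{-act}\big)|\psi|^2\ge0
\qquad\text{for }t\ge t_0,
\end{equation}
with $t_0$ independent of $z$. This is where \eqref{eq:raydecay} is needed.

For $t\ge t_0$ and $x\ge ct$ we define a matrix $\Phi(t,x,z)$ as follows. We
start from the identity at $(t_0,ct_0)$, solve \eqref{eq:ray} up to $(t,ct)$,
and then solve \eqref{eq:dirac} up to $(t,x)$. The matrix $\Phi$ is holomorphic
for $|\eta|<a/2$, has determinant 1, and is in $SU(1,1)$ for real $z$. By the
reflection principle,
\begin{equation}\label{eq:symmetry}
|\Phi(t,x,\overline z)|=|\Phi(t,x,z)| .
\end{equation}
By Lemma \ref{lem:time}(2),
\begin{equation}\label{eq:p}
\Phi(t,x,z)p(z)=\psi^+(t,x,z),\quad\text{where }p(z):=\psi^+(t_0,ct_0,z).
\end{equation}

The solution $\psi^-$ has no such property, because it feels the perturbation.
The next lemma provides a substitute for it.

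\begin{lemma}\label{lem:future}
There are functions $q(z)\in\C^2$ and $\fg(t,x,z)$, holomorphic in
$z\in\Omega$, such that $\det(p,q)=1$ and, for $t\ge t_0$ and $x\ge ct$,
\begin{equation}\label{eq:q}
\Phi(t,x,z)q(z)=\frac{e^{-\frac\im2(zx-z^2t)-\Lambda}}{1-f\fg}\binom\fg1,
\qquad|\fg|\le1 .
\end{equation}
\end{lemma}

\begin{proof}
For $s>t_0$ the vector $\Phi(s,cs,z)^{-1}\binom01$ has negative form, by
\eqref{eq:formt}. So it is a multiple of $\binom{\fg_s}1$, with $\fg_s$
holomorphic in $\Omega$ and $|\fg_s|<1$. Also by \eqref{eq:formt}, we have
$[\Phi(t,ct,z)\binom{\fg_s}1]<0$ for $t_0\le t\le s$.

By Montel's theorem, $\fg_s$ converges to some $\fg_\infty$ along a sequence
$s\to\infty$. The nonzero vector $\Phi(t,x,z)\binom{\fg_\infty}1$ has
nonpositive form at $x=ct$, and by \eqref{eq:formx} at all $x\ge ct$. So it is
a multiple of some $\binom\fg1$ with $|\fg|\le1$. Since $|f|<1$, we can take
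for $q$ the multiple of $\binom{\fg_\infty}1$ with $\det(p,q)=1$. The factor in
\eqref{eq:q} is then dictated by $\det\Phi=1$.
\end{proof}

Lemma \ref{lem:weyl}(2) gives
\begin{equation}\label{eq:fg}
|1-f\fg|^{-1}\le2e^{2\Re\Lambda}.
\end{equation}
At $(t_0,ct_0)$ the functions $f$, $\fg$ and $e^{-\Lambda}$ are bounded and
holomorphic in $\Omega$. Let $\mathcal K$ be the set of the $k>c$ at which they
have nontangential limits, the last one nonzero. This set has full measure in
$(c,\infty)$. At $k\in\mathcal K$ the vectors $p$ and $q$ have finite
nontangential limits $p(k)$ and $q(k)$. These are our scattering data. We set
\begin{equation}\label{eq:nu}
\nu(k)=\log\frac{|\det(p(k),q(k))|^2}{|[p(k)]\,[q(k)]|},\qquad
\nu_t(k)=-\log(1-|f(t,ct,k)|^2),
\end{equation}
allowing for the moment $\nu(k)=+\infty$. The ratio defining $\nu$ is unchanged
if we rescale the two vectors, or apply to both the same element of $SU(1,1)$.

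\begin{lemma}\label{lem:mass}
We have $2\pi\,d\mu\le\nu\,dk$ on $(c,\infty)$. Furthermore
$\nu_t\le\nu+2|L_t|$ almost everywhere on $(c,\infty)$, for a family $L_t$,
$t\ge t_0$, which is bounded in $L^2_{loc}(c,\infty)$.
\end{lemma}

\begin{proof}
Let $L_t(z)=\log(1-f\fg)(t,ct,z)$. Since $\Phi(t,ct,k)\in SU(1,1)$, for almost
every $k>c$ the boundary values at $(t,ct)$ satisfy
\[
e^{\nu}=\frac{|1-f\fg|^2}{(1-|f|^2)(1-|\fg|^2)} .
\]
Hence
\begin{equation}\label{eq:nut}
\nu_t\le\nu-2\Re L_t .
\end{equation}

We have $|\Im L_t|\le\pi/2$ in $\Omega$. By Lemma \ref{lem:weyl}(1), $L_t(z)$
is bounded in $t$ for each fixed $z$. So, after mapping $\Omega$ conformally
onto the disk, $L_t$ is bounded in the Hardy space $H^2$. The conformal map
extends analytically across $(c,\infty)$, and thus $L_t$ is bounded in
$L^2_{loc}(c,\infty)$.

By Lemma \ref{lem:velocity}(3), $L_{\tau_n}\to0$ pointwise in $\Omega$. It
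follows that $L_{\tau_n}\rightharpoonup0$ in the Hardy space, and so in
$L^2_{loc}(c,\infty)$. On the other hand, the measures $\nu_{\tau_n}dk$ have
bounded mass. By Lemmas \ref{lem:weyl}(4) and \ref{lem:velocity}(3), their
Poisson integrals converge to that of $2\pi1_{(c/2,\infty)}\mu$. So they
converge vaguely to this measure. We conclude by passing to the limit in
\eqref{eq:nut}.
\end{proof}

\section{Dispersion}\label{sec:dispersion}

Let $\chi(y)=\max\{1-|y|,0\}$. For $k>0$ and $t>\max\{1,16a^{-2}\}$ we define
\begin{equation}\label{eq:theta}
\theta(t,k)=2\int\chi(y)\,
\Im\Lambda\big(t,\,2kt+\sqrt t\,y,\,k+\im/\sqrt t\,\big)\,dy .
\end{equation}
We also set
\[
w(t,k)=\sqrt{2\im t}\,e^{-\im k^2t}u(t,2kt),
\]
so that $\|w(t)\|_{L^2}=\|u(t)\|_{L^2}$. Our aim is the convergence of
$e^{-\im\theta}w$. There are three steps.
\begin{itemize}
\item[(i)] Rescale around a typical ray $x=2kt$ and identify the weak limit.
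\item[(ii)] Deduce strong convergence from Lemma \ref{lem:mass}.
\item[(iii)] Differentiate the phase.
\end{itemize}

For $k>c$ we use the variables $x=2kt+\sqrt t\,y$ and $z=k+\zeta/\sqrt t$. With
$\alpha=kx-k^2t+\theta(t,k)$, we set
\[
U=\sqrt t\,e^{-\im\alpha}u,\quad \Psi=e^{-\frac\im2\alpha\sigma_3}\Phi,\quad
\widetilde f=e^{\im\alpha}f,\quad\widetilde g=e^{-\im\alpha}\fg,\quad
\widetilde\Lambda=\Lambda-\tfrac\im2\theta(t,k).
\]
These are functions of $(y,\zeta)$ depending on the parameters $(t,k)$. As
$t\to\infty$, the conditions $x\ge ct$ and $z\in\Omega$ come to include any
bounded subset of $\R\times\C_+$. We have
\begin{equation}\label{eq:Uw}
U(y)=(2\im)^{-1/2}e^{\im y^2/4}e^{-\im\theta(t,k)}\,
w\big(t,k+y/(2\sqrt t)\big).
\end{equation}
Equations \eqref{eq:dirac} and \eqref{eq:riccati} hold for $\Psi$,
$\widetilde f$ and $\widetilde g$, with $(u,x,z)$ replaced by $(U,y,\zeta)$.
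Moreover
\begin{equation}\label{eq:normalization}
\widetilde\Lambda_y=U\widetilde f,\qquad
\int\chi(y)\Im\widetilde\Lambda(y,\im)\,dy=0,
\end{equation}
and \eqref{eq:p}--\eqref{eq:q} become
\begin{equation}\label{eq:columns}
\Psi p=e^{\frac\im2(\zeta y-\zeta^2)+\widetilde\Lambda}\binom1{\widetilde f},
\qquad
\Psi q=\frac{e^{-\frac\im2(\zeta y-\zeta^2)-\widetilde\Lambda}}
{1-\widetilde f\widetilde g}\binom{\widetilde g}1 .
\end{equation}

Let $G_t(K)$ be the set of the $k\in\mathcal K$ at which the Hardy--Littlewood
maximal functions of $\nu_t$ and of $|w(t)|^2$ are at most $K$. By
\eqref{eq:plancherel} and the maximal inequality,
\begin{equation}\label{eq:good}
|(c,\infty)\setminus G_t(K)|\lesssim1/K .
\end{equation}
Step (i) is the content of the next proposition.

\begin{proposition}\label{prop:blowup}
Suppose that $t_n\to\infty$ and that $k\in G_{t_n}(K)$ for all $n$. Then, along
$t_n$,
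\begin{equation}\label{eq:limitU}
U\rightharpoonup(2\im)^{-1/2}W(k)e^{\im y^2/4}
\quad\text{weakly in }L^2_{loc}(\R).
\end{equation}
The number $W(k)\in\C$ depends neither on the sequence nor on $K$, and
\begin{equation}\label{eq:amplitude}
2\pi|W(k)|^2=\nu(k).
\end{equation}
The pairs $(\widetilde f,\widetilde\Lambda)$ are precompact for locally uniform
convergence in $\R\times\C_+$. Each of their limits satisfies
$\widetilde\Lambda_\zeta=-2\widetilde\Lambda_y$.
\end{proposition}

We defer the proof to Subsection \ref{subsec:rigidity}, and first deduce
Theorem \ref{thm:main}.

\subsection{Strong convergence}

By \eqref{eq:good}, for almost every $k>c$ there is a $K$ such that
$k\in G_n(K)$ for infinitely many integers $n$. So $W$ is defined almost
everywhere in $(c,\infty)$, and it is measurable. Consider the averages
\[
(A_tv)(k)=\int\chi(y)\,v\big(k+y/(2\sqrt t)\big)dy .
\]
By \eqref{eq:Uw} and \eqref{eq:limitU}, for each $K$ the function
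$1_{G_t(K)}|e^{-\im\theta}A_tw-W|$ tends to 0 almost everywhere as
$t\to\infty$. By \eqref{eq:good}, it follows that $e^{-\im\theta}A_tw\to W$
locally in measure.

Let $\varphi\in C_c^\infty(c,\infty)$ be real. We have
$A_t(\varphi w)-\varphi A_tw\to0$ in $L^2$, and $A_t$ is a contraction. Fatou's
lemma, Lemma \ref{lem:mass} and \eqref{eq:amplitude} give
\begin{equation}\label{eq:chain}
\begin{aligned}
\|\varphi W\|_{L^2}^2&\le\liminf_{t\to\infty}\|A_t(\varphi w)\|_{L^2}^2
\le\limsup_{t\to\infty}\|A_t(\varphi w)\|_{L^2}^2\\
&\le\lim_{t\to\infty}\|\varphi w\|_{L^2}^2
=\int\varphi^2d\mu\le\|\varphi W\|_{L^2}^2 .
\end{aligned}
\end{equation}
So all these quantities are equal and finite. Convergence in measure together
with convergence of the norms yields
$e^{-\im\theta}A_t(\varphi w)\to\varphi W$ in $L^2$.

Define $h_t$ by $\widehat h_t=\varphi w(t)$. The operator $A_t$ multiplies
$h_t(x)$ by $(\sin s/s)^2$, with $s=x/(4\sqrt t)$. Hence the equalities in
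\eqref{eq:chain} force
\begin{equation}\label{eq:concentration}
\lim_{t\to\infty}\|h_t\|_{L^2(|x|\ge\varepsilon\sqrt t)}=0
\quad\text{for all }\varepsilon>0 .
\end{equation}
In particular $A_t(\varphi w)-\varphi w\to0$ in $L^2$, and so
\begin{equation}\label{eq:strong}
e^{-\im\theta(t)}\varphi w(t)\to\varphi W\quad\text{in }L^2 .
\end{equation}

Neither $\theta$ nor $w$ depends on $c$. So $W$ does not depend on $c$ either,
and is defined on $(0,\infty)$. For $k<0$ we define $\theta(t,k)$ and $W(k)$ as
the values at $-k$ of the same objects for the solution $u(t,-x)$. Then
$W\in L^2(\R)$, and \eqref{eq:concentration}--\eqref{eq:strong} hold for all
real $\varphi\in C_c^\infty(\R\setminus\{0\})$. We set $\widehat h_+=W$.

Recall the formula
\[
(e^{\im t\partial_x^2}h)(x)=(2\im t)^{-1/2}e^{\im x^2/4t}\,
\big(e^{\im(\cdot)^2/4t}h\big)^{\wedge}(x/2t).
\]
By \eqref{eq:concentration} we have $(e^{\im x^2/4t}-1)h_t\to0$ in $L^2$. Thus
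\begin{equation}\label{eq:cutoff}
\varphi(x/2t)u(t)=e^{\im t\partial_x^2}h_t+o_{L^2}(1)
=e^{\im t\partial_x^2}e^{\im\theta(t,D)}\varphi(D)h_++o_{L^2}(1).
\end{equation}
Let $\varphi$ increase to $1_{\R\setminus\{0\}}$. Then \eqref{eq:strong} and
\eqref{eq:cutoff} yield \eqref{eq:physical}. Together with the last statement
of Lemma \ref{lem:velocity}(2), they yield \eqref{eq:decomp}. Finally,
\eqref{eq:cutoff} and Fatou's lemma give
$\|\varphi(D)h_+\|_{H^1}\le\sup_t\|u(t)\|_{H^1}$ when $0\le\varphi\le1$. So
$h_+\in H^1$.

\subsection{The phase}

Let $I\subset(c,\infty)$ be a compact interval. We differentiate
\eqref{eq:theta} by means of \eqref{eq:Lambdat}. For $k\in I$ we get
\[
t\,\partial_t\theta=J(t,k)+O(te^{-act}),
\]
where, with everything evaluated at $\zeta=\im$,
\begin{equation}\label{eq:J}
J=2\Im\int\chi\Big(\im\widetilde\Lambda_{yy}+\im\widetilde\Lambda_y^2
+\big(\tfrac y2-2\zeta\big)\widetilde\Lambda_y
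-\tfrac\zeta2\widetilde\Lambda_\zeta-2\im|U|^2\Big)dy .
\end{equation}
In the first term we move one derivative onto $\chi$. We have
$|\widetilde\Lambda_y|\le|U|$. Since $\Re\widetilde\Lambda\ge0$ in $\C_+$, we
also have $|\widetilde\Lambda_\zeta|\le\Re\widetilde\Lambda$ at $\zeta=\im$. So
Lemma \ref{lem:weyl}(2) gives
\[
|J(t,k)|\lesssim1+\int_{-2}^2|U|^2dy+\Re\Lambda(t,ct,k+\im/\sqrt t).
\]
Along any sequence $t_n\to\infty$ the right hand side is uniformly integrable
on $I$. For the second term this follows from \eqref{eq:Uw} and
\eqref{eq:strong}. For the third it follows from Lemmas \ref{lem:weyl}(4) and
\ref{lem:mass}, since $\nu=2\pi|W|^2\in L^1$. It is therefore enough to show
that $J(t_n)\to-|W|^2$ in measure along a subsequence.

By \eqref{eq:Uw}, \eqref{eq:concentration} and \eqref{eq:strong},
\[
\int_I\int_{-1}^1\big|U-(2\im)^{-1/2}W(k)e^{\im y^2/4}\big|^2dy\,dk\to0 .
\]
We pass to a subsequence along which the inner integral tends to 0 for almost
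every $k$. Fix such a $k$, and consider the indexes $n$ with $k\in G_{t_n}(K)$.
By Proposition \ref{prop:blowup} we can pass to the limit in \eqref{eq:J} along
further subsequences. In each limit we have $U_y=\frac\im2yU$ and
$\widetilde\Lambda_y=U\widetilde f$, so \eqref{eq:riccati} gives
\[
\im\widetilde\Lambda_{yy}+\im\widetilde\Lambda_y^2
=\im|U|^2+\big(\zeta-\tfrac y2\big)\widetilde\Lambda_y .
\]
Since $\widetilde\Lambda_\zeta=-2\widetilde\Lambda_y$, the bracket in
\eqref{eq:J} reduces to $-\im|U|^2=-\frac\im2|W(k)|^2$. Hence
$1_{G_{t_n}(K)}(J(t_n)+|W|^2)\to0$ almost everywhere in $I$. By \eqref{eq:good}
we have convergence in measure. This proves \eqref{eq:phaselaw}, and completes
the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Proposition \ref{prop:blowup}}\label{subsec:rigidity}

\emph{Step 1: compactness.} By \eqref{eq:Uw} and the definition of $G_t(K)$,
the functions $U$ are bounded in $L^2_{loc}$. Poisson integrals are dominated
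by the maximal function. So Lemma \ref{lem:weyl}(2),(4) gives
\begin{equation}\label{eq:axis}
0\le\Re\widetilde\Lambda(y,\im s)\le K+1+\int_y^{y+1}|U|\le C_y
\quad\text{for }s\ge1 .
\end{equation}
By Harnack's inequality,
\begin{equation}\label{eq:harnack}
\Re\widetilde\Lambda(y,\zeta)\le C_y\frac{1+|\zeta|^2}{\Im\zeta}
\quad\text{in }\C_+ .
\end{equation}
Since $k\in\mathcal K$, a bound of the same form holds for
$\Re\Lambda(t_0,ct_0,k+\zeta/\sqrt t)$, and it controls $p$ and $q$.

Fix $L>0$. We solve \eqref{eq:columns} for $\Psi$ using $\det(p,q)=1$, and
apply \eqref{eq:fg} and \eqref{eq:symmetry}. For large $n$ we obtain
\[
\log|\Psi(0,\zeta)|\le C_L/|\Im\zeta|\quad\text{for }|\zeta|\le L .
\]
Consider the square with vertices $\pm L$ and $\pm\im L$. The function
\[
\log|\Psi(0,\zeta)|-2C_L\Re\Big(\frac1{L-\zeta}+\frac1{L+\zeta}\Big)
\]
is subharmonic and bounded above in this square, and it is nonpositive on the
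boundary away from $\pm L$. So it is nonpositive inside. Since $L$ is
arbitrary, the $\Psi(0,\cdot)$ form a normal family in $\C$.

We now use the equation in $y$, \eqref{eq:normalization}, and the theorems of
Montel and Ascoli. Along a subsequence, $U$ converges weakly in $L^2_{loc}$,
$\Psi$ converges locally uniformly in $\R\times\C$, and
$\widetilde f,\widetilde g,\widetilde\Lambda$ converge locally uniformly in
$\R\times\C_+$. For the rest of the proof we denote the limits by
$U,\Psi,f,g,\Lambda$. They satisfy the same differential equations in $y$, and
also \eqref{eq:normalization}, \eqref{eq:columns}, \eqref{eq:axis} and
\eqref{eq:harnack}. By Lemma \ref{lem:weyl}(2) we have $|f|<1$. The matrix
$\Psi$ is entire in $\zeta$, and belongs to $SU(1,1)$ for real $\zeta$. What we
have gained is that the vectors $p=p(k)$ and $q=q(k)$ in \eqref{eq:columns} no
longer depend on $\zeta$.

\medskip
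\emph{Step 2: an equation in $\zeta$.} The matrix $\cA=\Psi_\zeta\Psi^{-1}$ is
traceless and entire in $\zeta$. Set $\lambda=\Lambda_\zeta+\frac\im2y-\im\zeta$.
Differentiating \eqref{eq:columns} we get
\begin{equation}\label{eq:A}
\begin{aligned}
\cA\binom1f&=\lambda\binom1f+\binom0{f_\zeta},\\
\cA\binom g1&=-\big(\lambda+\partial_\zeta\log(1-fg)\big)\binom g1
+\binom{g_\zeta}0 .
\end{aligned}
\end{equation}
The Schwarz--Pick lemma gives, in $\C_+$,
\[
|f_\zeta|,\,|g_\zeta|\le\frac1{\Im\zeta},\qquad
|\Lambda_\zeta|\le\frac{\Re\Lambda}{\Im\zeta},\qquad
\frac1{1-|f|}\le C_y\frac{1+|\zeta|^2}{\Im\zeta}.
\]
So $|\cA|\le C_y(1+|\zeta|)^{m}|\Im\zeta|^{-m'}$ for some $m$ and $m'$. By
reflection this holds also in the lower half plane. We apply the submean value
inequality to $\log|\cA|$ on unit disks, and find that $\cA$ has polynomial
growth in $\C$. Hence $\cA$ is a polynomial in $\zeta$.

We compute it by letting $\zeta=\im s$ with $s\to\infty$. By
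\eqref{eq:riccati},
\[
|f(y,\im s)|+|g(y,\im s)|\le2e^{-s}+2\int_{-1}^1e^{-s|y'|}|U(y+y')|dy'\to0 .
\]
Also $f_\zeta$, $g_\zeta$ and, by \eqref{eq:axis}, $\Lambda_\zeta$ tend to 0.
So \eqref{eq:A} gives $\cA=-\im\zeta\sigma_3+o(s)$. Thus
$\cA=-\im\zeta\sigma_3+B(y)$, where $B(y)=\cA(y,0)$ is locally absolutely
continuous. The first component of the first equation in \eqref{eq:A} now reads
\begin{equation}\label{eq:firstrow}
\Lambda_\zeta+\tfrac\im2y=B_{11}+B_{12}f .
\end{equation}
Letting $s\to\infty$ again, we find $B_{11}=\frac\im2y$.

The compatibility of the equations in $y$ and $\zeta$ means that
$\cA_y=\frac\im2\sigma_3+\cX\cA-\cA\cX$, where $\cX$ is built from $U$ and
$\zeta$. Its terms of degree one in $\zeta$ give $B_{12}=-2U$ and
$B_{21}=-2\overline U$. Its $(1,2)$ entry of degree zero gives $U_y=B_{11}U$.
Therefore
\[
U=U_0e^{\im y^2/4}
\]
for some $U_0\in\C$, and \eqref{eq:firstrow} becomes
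$\Lambda_\zeta=-2\Lambda_y$.

\medskip
\emph{Step 3: the modulus of $U_0$.} Set $\beta=2|U_0|^2$. The vectors
$P=\Psi(0,\zeta)p$ and $Q=\Psi(0,\zeta)q$ solve
\begin{equation}\label{eq:LZ}
Y'=\begin{pmatrix}-\im\zeta&-2U_0\\-2\overline U_0&\im\zeta\end{pmatrix}Y .
\end{equation}
By \eqref{eq:columns}, \eqref{eq:fg} and \eqref{eq:harnack}, $P$ tends to 0
along $\arg\zeta=3\pi/4$, and $Q$ tends to 0 along $\arg\zeta=\pi/4$. Since
Wronskians are constant, this determines each of them up to a factor.

If $\beta=0$, then $P$ and $Q$ are multiples of $\binom10$ and $\binom01$, and
$\nu(k)=0$. Let $\beta>0$. In the variable $\xi=\sqrt2e^{-3\pi\im/4}\zeta$, the
component $P_1$ solves Weber's equation
\[
\partial_\xi^2P_1=\big(\tfrac14\xi^2-\im\beta-\tfrac12\big)P_1
\]
and tends to 0 as $\xi\to+\infty$. So it is a multiple of the parabolic
cylinder function $D_{\im\beta}(\xi)$. We use the classical formulas
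\cite[Chapters 5 and 12]{NIST}
\[
\frac{D_{\im\beta}'(0)}{D_{\im\beta}(0)}
=-\sqrt2\,\frac{\Gamma(\frac{1-\im\beta}2)}{\Gamma(-\frac{\im\beta}2)},\quad
|\Gamma(\tfrac12+\im s)|^2=\frac\pi{\cosh\pi s},\quad
|\Gamma(\im s)|^2=\frac\pi{s\sinh\pi s}.
\]
Since $\partial_\zeta P_1(0)=-2U_0P_2(0)$, the number $\varsigma=P_2(0)/P_1(0)$
satisfies $|\varsigma|^2=\tanh(\pi\beta/2)$.

The vector with components $-\overline{P_2(-\overline\zeta)}$ and
$\overline{P_1(-\overline\zeta)}$ solves \eqref{eq:LZ} and tends to 0 along
$\arg\zeta=\pi/4$. So $Q(0)$ is a multiple of $\binom{-\overline\varsigma}1$.
Since $\Psi(0,0)\in SU(1,1)$, we conclude from \eqref{eq:nu} that
\[
e^{\nu(k)}=\Big(\frac{1+|\varsigma|^2}{1-|\varsigma|^2}\Big)^2=e^{2\pi\beta}.
\]
With $W(k)=\sqrt{2\im}\,U_0$, this is \eqref{eq:amplitude}.

\medskip
\emph{Step 4: the argument of $U_0$.} Let $(U_0^\sharp,\Psi^\sharp,
\Lambda^\sharp)$ be another limit at the same $k$, for any sequence and any
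$K$. By Step 3 we have $U_0^\sharp=e^{2\im\gamma}U_0$ with $\gamma$ real, and we
may assume $U_0\ne0$. The matrices $\Psi^\sharp$ and $e^{\im\gamma\sigma_3}\Psi$
solve the same equations in $y$ and $\zeta$. So
$\Psi^\sharp=e^{\im\gamma\sigma_3}\Psi Z$, with $Z\in SU(1,1)$ constant.

By the uniqueness of the decaying solutions, $Zp=\lambda_0p$ and
$Zq=\lambda_0^{-1}q$ for some $\lambda_0$. We have $[p]\neq0$ because
$|\varsigma|<1$, and so $|\lambda_0|=1$. We have $[p,q]\neq0$ because
$\varsigma\ne0$, and so $\lambda_0^2=1$. Thus $Z=\pm1$, and
$e^{\Lambda^\sharp-\Lambda}=\pm e^{\im\gamma}$. It follows that
$\Lambda^\sharp-\Lambda$ is an imaginary constant, which vanishes by
\eqref{eq:normalization}. Hence $e^{2\im\gamma}=1$. The limit $U_0$ is
therefore unique, and \eqref{eq:limitU} holds for the whole sequence. \qed

\section{Low and high frequencies}\label{sec:complete}

In this section we prove Theorem \ref{thm:complete}. We must exclude that some
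mass escapes with zero velocity, and that some energy escapes with infinite
velocity. Notice that (H3) implies \eqref{eq:weakH3}, so that $\mu$ is defined
on $\R$.

\subsection{No mass at zero velocity}

\begin{lemma}\label{lem:low}
Assume (H1)--(H2) and one of the following conditions:
\begin{itemize}
\item[(a)] $F\equiv0$;
\item[(b)] $u$ and $F$ are odd in $x$, $u=0$ for $|x|\le1$, and both $\ell(t)$
and $\|e^{-a|x|/2}u(t)\|_{H^1}$ belong to $L^2(0,\infty)$.
\end{itemize}
Then $\mu(\{0\})=0$.
\end{lemma}

\begin{proof}
Let $z=\kappa(1+\im)$, with $0<\kappa\le\min\{1,a/4\}$, and set
$m_\kappa(t)=\kappa\Re\Lambda_*(t,z)$. By Lemma \ref{lem:velocity}(3),
\[
\lim_{n\to\infty}m_\kappa(\tau_n)\ge\mu(\{0\})/2 .
\]
For fixed $T$, the functions $\kappa f(T,\cdot,z)$ are bounded in $L^2$ by
Lemma \ref{lem:weyl}(1), and they tend uniformly to 0 as $\kappa\to0$. So they
tend weakly to 0, and $m_\kappa(T)\to0$. It is then enough to prove that,
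uniformly in $\kappa$,
\begin{equation}\label{eq:lowgoal}
\int_T^\infty|m_\kappa'|\,dt\lesssim\|\ell\|_{L^2(T,\infty)} .
\end{equation}
In case (a) we have $m_\kappa'=0$ by Lemma \ref{lem:time}(3). We turn to case
(b).

Let $f_\flat=f/(1-fg)$ and $g_\flat=g/(1-fg)$. By \eqref{eq:riccati},
\[
\partial_xf_\flat=-\im zf_\flat+\overline u\,\frac{1+fg}{1-fg},\qquad
\partial_xg_\flat=\im zg_\flat+u\,\frac{1+fg}{1-fg}.
\]
By Lemma \ref{lem:weyl}(1) we have
$\kappa|1-fg|^{-1}\le2\kappa(1+N)\lesssim1$. Hence
\[
\kappa|f_\flat(x)-f_\flat(0)|\lesssim
e^{\kappa|x|}\Big(\kappa^2|x||f_\flat(0)|+\Big|\int_0^x|u|dy\Big|\Big),
\]
and similarly for $g_\flat$. Since $\int F\,dx=0$, we may subtract
$f_\flat(0)$ and $g_\flat(0)$ in Lemma \ref{lem:time}(3). This gives
\begin{equation}\label{eq:mprime}
|m_\kappa'|\lesssim\ell(t)\Big(\kappa^2|f_\flat(t,0)|+\kappa^2|g_\flat(t,0)|
+\|e^{-a|x|/2}u(t)\|_{L^2}\Big).
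\end{equation}

Let $f_\pm$, $N_\pm$ and $S_\pm$ be the values of $f$, $N$ and $S$ at $x=0$ and
$z=\kappa(\pm1+\im)$. Since $u$ is odd, uniqueness in \eqref{eq:riccati} gives
$g(x,z)=\overline{f(-x,-\overline z)}$. Therefore
\[
|f_\flat(t,0)|+|g_\flat(t,0)|\lesssim S_++S_- .
\]
At $x=0$ we have $\cT=-\frac\im2z^2\sigma_3$. So Lemma \ref{lem:time}(1) yields
\[
\partial_tf_\pm=\mp2\kappa^2f_\pm+\cR_{21}-2\cR_{11}f_\pm-\cR_{12}f_\pm^2 .
\]
By \eqref{eq:R}, $\cR$ is the sum of an element of $su(1,1)$ of size $O(\ell)$
and of a remainder $O(\kappa\ell)$. The former contributes
$O(\ell|f_\pm|(1-|f_\pm|^2))$ to $\partial_t|f_\pm|^2$, and the latter
$O(\kappa\ell|f_\pm|)$. We multiply by $(1+N_\pm)^2$ and use
$\kappa(1+N_\pm)\lesssim1$. The result is
\[
|\partial_tN_\pm\pm4\kappa^2S_\pm^2|\le C\ell S_\pm
\le2\kappa^2S_\pm^2+C'\kappa^{-2}\ell^2 .
\]
Integrating in time, we get
\[
\kappa^4\int_0^\infty S_\pm^2dt\lesssim
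\kappa^2\sup_tN_\pm+\|\ell\|_{L^2}^2\lesssim1 .
\]
Now \eqref{eq:lowgoal} follows from \eqref{eq:mprime} by the Cauchy--Schwarz
inequality.
\end{proof}

Assume (H1)--(H3). We claim that $\mu(\{0\})=0$. If $F\equiv0$ this is case
(a). Otherwise, let $b$ be smooth, with $b=0$ for $x\le1$ and $b=1$ for
$x\ge2$. The function $bu$ solves \eqref{NLS} with source
\[
bF+2(b-b^3)|u|^2u+2b'u_x+b''u .
\]
By (H3), the odd extension of $bu$ from $x>0$ falls under case (b). Hence
\[
\lim_{\delta\to0}\limsup_{t\to\infty}\|u(t)\|_{L^2(2\le x\le\delta t)}=0 .
\]
The same is true on the negative half line. By (H3), the mass in $|x|\le2$
tends to 0 along a sequence of times. So $\mu(\{0\})=0$, as claimed.

Together with \eqref{eq:decomp} and \eqref{eq:physical}, the claim gives
\begin{equation}\label{eq:L2}
\lim_{t\to\infty}\|r(t)\|_{L^2(\R)}=0 .
\end{equation}
By \eqref{eq:physical}, the mass of $u(t)$ on unit intervals then tends
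uniformly to 0. So (H1) implies
\begin{equation}\label{eq:Linfty}
\lim_{t\to\infty}\|u(t)\|_{L^\infty}=0 .
\end{equation}

\subsection{No energy at infinite velocity}

For $\kappa\ge\max\{1,a\}$ we set
\[
E_\kappa(t)=\kappa^2\big(\|u(t)\|_{L^2}^2-\kappa\Re\Lambda_*(t,\im\kappa)\big).
\]
By Lemma \ref{lem:weyl}(3), uniformly in $\kappa$,
\begin{equation}\label{eq:Ekappa}
E_\kappa(t)=\int\frac{\kappa^2k^2}{\kappa^2+k^2}|\widehat u(t,k)|^2dk
+O(\|u(t)\|_{L^\infty}^2).
\end{equation}

Let $\Pi_\kappa=\kappa^2(\kappa^2-\partial_x^2)^{-1}$, which is the convolution
with $\frac\kappa2e^{-\kappa|x|}$. At $z=\im\kappa$, Lemma \ref{lem:weyl}(1)
gives $|f|+|g|\lesssim\kappa^{-1}\Pi_\kappa|u|\lesssim\kappa^{-1}$, and shows
that $|1-fg|$ is bounded below. Let $f_1$ and $g_1$ be the linear parts of $f$
and $g$. By \eqref{eq:duhamel} and its analogue for $g$,
\[
\Big|\frac f{1-fg}-f_1\Big|+\Big|\frac g{1-fg}-g_1\Big|
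\lesssim\kappa^{-3}\Pi_\kappa|u|,\qquad
g_1-\overline f_1=2\kappa^{-1}\Pi_\kappa u .
\]
We also have $\frac d{dt}\|u\|_{L^2}^2=2\Re\int\im\overline Fu\,dx$ and
$\kappa^2(1-\Pi_\kappa)=-\partial_x^2\Pi_\kappa$. Hence Lemma \ref{lem:time}(3)
yields
\[
E_\kappa'=2\Re\int\im\overline F_x\,\Pi_\kappa u_x\,dx
+O\Big(\int|F|\,\Pi_\kappa|u|\,dx\Big).
\]
The operators $\Pi_\kappa$ are uniformly bounded for the norm
$\|e^{-a|x|/2}\cdot\|_{L^2}$. So, by (H3), $\int_T^\infty|E_\kappa'|dt\to0$ as
$T\to\infty$, uniformly in $\kappa$.

By \eqref{eq:L2}--\eqref{eq:Ekappa} we have
$\lim_{t\to\infty}E_\kappa(t)\le\|\partial_xh_+\|_{L^2}^2$. We integrate
$E_\kappa'$ on $(T,\infty)$, let $\kappa\to\infty$ in \eqref{eq:Ekappa}, and
then let $T\to\infty$. This gives
\[
\limsup_{T\to\infty}\|u_x(T)\|_{L^2}\le\|\partial_xh_+\|_{L^2}.
\]
The functions $e^{-\im\theta(t,D)}e^{-\im t\partial_x^2}u(t)$ converge to $h_+$
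in $L^2$, by \eqref{eq:L2}, and hence weakly in $H^1$. The last inequality
makes the convergence strong in $H^1$. This proves Theorem \ref{thm:complete}.
\qed

\section{Application to equations with a potential}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm:repulsive}]
We take $F=Vu$ and $a=a_0/2$. Conservation of mass and energy gives
(H1)--(H2). It remains to check (H3) when $V\not\equiv0$. We do this by a
virial argument as in \cite{KMM}.

For $0<\alpha\le1$ let $\phi(x)=\int_0^xe^{-2\alpha|y|}dy$ and
$v=e^{-\alpha|x|}u$. By \eqref{eq:local},
\[
\frac d{dt}\int\phi\,j\,dx=2\|v_x\|_{L^2}^2-2\alpha|v(0)|^2
+\int\phi'|u|^4dx-\int\phi V'|u|^2dx .
\]
We have $-\phi V'\ge0$. On some interval this function has a positive lower
bound independent of $\alpha$. Hence
\[
|v(0)|^2\le C\Big(\|v_x\|_{L^2}^2-\int\phi V'|u|^2dx\Big),
\]
with $C$ independent of $\alpha$. We fix $\alpha\le a/4$ with $4\alpha C\le1$.
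Since $\int\phi j\,dx$ is bounded, $\|v_x\|_{L^2}^2+|v(0)|^2$ is integrable in
time. This quantity controls $\|e^{-\alpha|x|}v\|_{H^1}^2$, and so also
$\|e^{-a|x|/2}u\|_{H^1}^2$. The latter controls $\|e^{a|x|}Vu\|_{H^1}^2$. Thus
(H3) holds, and Theorem \ref{thm:complete} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trapping}]
We state what we need from \cite[Sections 1.1--1.2]{CM}, where the cubic
coefficient is 1; this is only a rescaling of $u$. Let $a_1$ be half the square
root of $\min_j|\omega_j|$.

There is a refined profile $\phi[\mathbf z]$, defined for small
$\mathbf z\in\C^n$. It is smooth in $\mathbf z$ with values in
$e^{-a_1|x|}H^1$, and
$\phi[e^{\im\vartheta}\mathbf z]=e^{\im\vartheta}\phi[\mathbf z]$. For suitable
real frequencies $\varpi(\mathbf z)=(\varpi_1,\dots,\varpi_n)(\mathbf z)$,
which act on $\mathbf z$ componentwise, the error
\[
\mathcal E[\mathbf z]=(-\partial_x^2+V+2|\phi[\mathbf z]|^2)\phi[\mathbf z]
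+\im D_{\mathbf z}\phi[\mathbf z](\im\varpi(\mathbf z)\mathbf z)
\]
satisfies
$\|e^{a_1|x|}\mathcal E[\mathbf z]\|_{H^1}\lesssim
\sum_{m\in\mathbf R_{\min}}|\mathbf z^m|$, where
$|\mathbf z^m|=\prod_j|z_j|^{|m_j|}$. When at most one component of $\mathbf z$
is nonzero, $\phi[\mathbf z]$ is the profile of a standing wave.

Set $a=\frac12\min\{a_0,a_1\}$. The main theorem of \cite{CM} says that, under
(H4)--(H6) and for $\|u_0\|_{H^1}$ small, we have
$u(t)=\phi[\mathbf z(t)]+v(t)$ with the following properties:
\begin{itemize}
\item[(1)] $\mathbf z\in C^1$ is small in $W^{1,\infty}$, and
$v\in C(\R,H^1)$ is bounded;
\item[(2)] the functions $|\dot{\mathbf z}+\im\varpi(\mathbf z)\mathbf z|$,
$\sum_{m\in\mathbf R_{\min}}|\mathbf z^m|$ and $\|e^{-a|x|/2}v\|_{H^1}$ belong
to $L^2(0,\infty)$;
\item[(3)] there is $j$ such that, as $t\to\infty$, $|z_j(t)|$ has a limit
$\rho_+$ and $z_l(t)\to0$ for $l\ne j$.
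\end{itemize}

Writing $\phi=\phi[\mathbf z(t)]$, we see that $v$ solves \eqref{NLS} with
\[
F=Vv+2\big(|\phi+v|^2(\phi+v)-|\phi|^2\phi-|v|^2v\big)+\mathcal E[\mathbf z]
-\im D_{\mathbf z}\phi[\mathbf z]
(\dot{\mathbf z}+\im\varpi(\mathbf z)\mathbf z).
\]
Every monomial in the second term contains a factor $\phi$ and a factor $v$, up
to conjugation. Therefore
\[
\|e^{a|x|}F\|_{H^1}\lesssim\|e^{-a|x|/2}v\|_{H^1}
+\sum_{m\in\mathbf R_{\min}}|\mathbf z^m|
+|\dot{\mathbf z}+\im\varpi(\mathbf z)\mathbf z| .
\]
By (1) and (2), $v$ satisfies (H1)--(H3). Theorem \ref{thm:complete} then gives
\[
v(t)=e^{\im t\partial_x^2}e^{\im\theta(t,D)}h_++o_{H^1}(1).
\]
Finally, let $Q_+=\phi[\rho_+\mathbf e_j]$, with $\mathbf e_j$ the $j$-th
coordinate vector, and let $\vartheta(t)$ be an argument of $z_j(t)$. By (3) we
have $\phi[\mathbf z(t)]=e^{\im\vartheta(t)}Q_++o_{H^1}(1)$.
\end{proof}

\end{document}
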